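\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Crow instability]{The Crow instability of vortex pairs for the 3D Euler equations}
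\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a pair of thin, smooth, counter-rotating vortex columns is linearly unstable to long waves for the 3D incompressible Euler equations. The unstable eigenvalue obeys the dispersion relation that Crow predicted in 1970. More generally, we reduce the slow unstable spectrum of any steady array of thin columns to that of an explicit finite matrix, up to a small error.
\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations on $\{(x,z):x\in\R^2,\ z\in\R\}$:
\begin{equation}\label{euler}
\pa_t\mathbf W+V\cdot\na\mathbf W-\mathbf W\cdot\na V=0,\qquad \curl V=\mathbf W,\qquad \dv V=0 .
\end{equation}
Write $x^\perp=(-x_2,x_1)$ and $\cN f=\frac1{2\pi}\log|\cdot|*f$. A planar vorticity $\mathbf W=\om(x)e_3$ is steady in a uniformly translating or rotating frame if
\begin{equation}\label{steady}
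U\cdot\na\om=0,\qquad U=\na^\perp\cN\om-c-\varpi x^\perp ,
\end{equation}
for some $c\in\R^2$ and $\varpi\in\R$. In that frame, take a perturbation with vorticity $e^{\la t+ikz}\eta(x)$, $\eta=(\eta_h,\eta_3)$, and velocity $e^{\la t+ikz}(v,w)(x)$. The linearized equations are
\begin{equation}\label{lin}
\left\{
\begin{aligned}
&(\la+U\cdot\na)\eta_h-\eta_h\cdot\na U=ik\om v,\\
&(\la+U\cdot\na)\eta_3+v\cdot\na\om=ik\om w,\\
&\dv\eta_h+ik\eta_3=0,
\end{aligned}\right.
\end{equation}
where $(v,w)\in L^2$ is given by the Biot--Savart law. For $k>0$ and $\re\la>0$, we call $\la$ an \emph{eigenvalue} if \eqref{lin} has a nonzero solution $\eta\in L^2(\R^2)$ supported in $\supp\om$.

The two vortices behind an aircraft develop long symmetric undulations, which grow until the vortices touch. Crow \cite{Crow} explained this in 1970. He replaced each vortex by a curve moving under the Biot--Savart law with a cut-off, which he calibrated on Kelvin's bending waves \cite{Kel}. Widnall, Bliss and Zalay \cite{WBZ} and Moore and Saffman \cite{MS} treated general cores by matched asymptotics. In filament models, co-rotating pairs are stable \cite{Jim}, and counter-rotating pairs are unstable for every ratio of circulations \cite{KMD}. See \cite{LLW} for a survey.

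These derivations are formal. For the Euler equations, filament dynamics has been justified under an unproved concentration hypothesis \cite{JSe} and for special solutions such as helices \cite{DPMW}. The model of \cite{KMD} has been derived from the Gross--Pitaevskii equation \cite{JSm}. The rigorous spectral theory of vortex columns concerns a single axisymmetric column \cite{GS,AO,MRZ}, and the recent work on the linearization at a dipole concerns planar perturbations \cite{DJ,LSZ,NV}. Geometric optics \cite{FV,LH} detects short-wave growth in the essential spectrum, which is a different mechanism. To our knowledge, Crow's instability has not been proved for the Euler equations.

The purpose of this paper is to prove it, together with Crow's formula. We measure lengths in units of the core radius.

\begin{definition}\label{def:array}
A \emph{core} is a smooth radial function $\om^0$ on $\R^2$ that is supported in $\overline{B_1}$, does not change sign, and satisfies $\om^0(0)\ne0$. We put
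\[
\gamma=\frac1{2\pi}\int\om^0dy,\qquad
\ell=\frac1{(2\pi\gamma)^2}\iint\log|y-y'|\,\om^0(y)\om^0(y')\,dydy'.
\]
Fix cores $\om_1^0,\dots,\om_n^0$ and distinct points $q_1,\dots,q_n$, and let $p_j=dq_j$. A \emph{thin array} is a family of smooth solutions $\om=\sum_j\om_j$ of \eqref{steady}, indexed by large $d$, such that
\[
\supp\om_j\subset B_{3/2}(p_j),\qquad \gamma_j\om_j\ge0,\qquad
\|\om_j(p_j+\cdot)-\om_j^0\|_{C^6}+|\varpi|\le Cd^{-2}.
\]
A \emph{thin pair} has $n=2$ and $q_1=-q_2=(\frac12,0)$. A \emph{Crow pair} is a thin pair with $\gamma_1=1$, $\varpi=0$, $c\parallel e_2$, and $\om$ odd in $x_1$.
\end{definition}

Any two cores form a thin pair, and any core with $\gamma=1$ forms a Crow pair (Proposition \ref{prop:exist}). Fix $A\ge2$. We consider the wave numbers and growth rates
\begin{equation}\label{range}
d^{-4/3}\le k\le Ad^{-1},\qquad d^2\la\in\Sigma_A:=\{\sigma\in\C:\ |\sigma|<A,\ |\sigma|<A\re\sigma\}.
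\end{equation}
Let $K_0,K_1$ be the modified Bessel functions and $C_E$ Euler's constant. Set $\kappa=kd$ and
\begin{equation}\label{crowf}
\chi_1=\kappa K_1(\kappa),\qquad \chi_2=\kappa^2K_0(\kappa)+\kappa K_1(\kappa),\qquad
s_j=\frac{\kappa^2}2\Big(\log\frac2k-C_E-\ell_j\Big).
\end{equation}
Here is our main result.

\begin{theorem}\label{thm:crow}
Let $\om$ be a Crow pair, and put
\[
\alpha=1-\chi_2+s_1,\qquad \beta=1+\chi_1-s_1,\qquad \epsilon_d=d^{-1}\log^2d .
\]
There is $C_0$ such that, for all large $d$ and all $k$ as in \eqref{range}, the following hold.
\begin{itemize}
\item[1.] If $\beta\ge C_0\epsilon_d$, there is exactly one eigenvalue $\la$ in $d^{-2}\Sigma_A$. It is real and positive, and
\[
|d^4\la^2-\alpha\beta|\le C_0\epsilon_d .
\]
The eigenspace has dimension one. The velocity of the eigenfunction is smooth and symmetric about the plane $x_1=0$.
\item[2.] If $\beta\le-C_0\epsilon_d$, there is no eigenvalue in $d^{-2}\Sigma_A$.
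\item[3.] Let $k=\tau/(d\sqrt{\log d})$ with $\tau$ fixed. The second case occurs for $\tau>2$. The first occurs for $0<\tau<2$, and then
\[
d^2\la\longrightarrow\frac\tau2\sqrt{4-\tau^2}\qquad\text{as }d\to\infty .
\]
\end{itemize}
\end{theorem}

The relation $d^4\la^2=\alpha\beta$ is Crow's. We deduce it from a result on general arrays. Define a real matrix $\cM$, acting on $X=(X_1,\dots,X_n)\in(\C^2)^n$, by
\begin{equation}\label{M}
\begin{aligned}
(\cM X)_j={}&-(d^2\varpi+\gamma_js_j)X_j^\perp\\
&+\sum_{l\ne j}\gamma_l\Big[\big(\na^2\log|q|\,X_j\big)^\perp-\na^2\big(K_0(\kappa|q|)\big)X_l^\perp\Big]_{q=q_j-q_l}.
\end{aligned}
\end{equation}
This is the linearized filament model, with $X_j$ the displacement of the $j$-th column.

\begin{theorem}\label{thm:array}
Let $\om$ be a thin array, let $d$ be large, and let $k$ be as in \eqref{range}. There is a holomorphic matrix function $\cR$ on $\Sigma_A$, with $\cR(\bar\sigma)=\overline{\cR(\sigma)}$ and $\|\cR\|\le C\epsilon_d$, such that $d^{-2}\sigma$ is an eigenvalue if and only if
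\[
\det\big(\sigma-\cM-\cR(\sigma)\big)=0 .
\]
The eigenspace is isomorphic to the kernel of $\sigma-\cM-\cR(\sigma)$ and consists of smooth functions.
\end{theorem}

\begin{corollary}\label{cor:pair}
Let $\om$ be any thin pair.
\begin{itemize}
\item[1.] Suppose $\gamma_1\gamma_2<0$, and let $s_*$ be the positive root of
\[
Q(s)=2(\gamma_1+\gamma_2)^2+2(\gamma_1^2+\gamma_1\gamma_2+\gamma_2^2)s+\gamma_1\gamma_2s^2 .
\]
If $k=\tau/(d\sqrt{\log d})$ with $0<\tau<\sqrt{2s_*}$, then for large $d$ there is a real eigenvalue $\la$, and $d^2\la$ has a positive limit.
\item[2.] Suppose $\gamma_1\gamma_2>0$, and let $\mathcal C$ be a compact subset of $\{\re\sigma>0\}$. For large $d$ and $k$ as in \eqref{range}, there is no eigenvalue in $d^{-2}\mathcal C$.
\end{itemize}
\end{corollary}

A few comments are in order.
\begin{itemize}
\item For circulations $\pm\Gamma$, the largest growth rate in Theorem \ref{thm:crow} is $(1+o(1))\Gamma/(2\pi d^2)$. It is attained near $\tau=\sqrt2$.
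\item The core enters \eqref{M} only through $\gamma$ and $\ell$, so no cut-off has to be calibrated. For the uniform disc one would get $\ell=-\frac14$, which is Kelvin's constant.
\item The cores need not be monotone, nor stable in two dimensions. The sign condition is Rayleigh's centrifugal criterion \cite{Ray}.
\item The results are linear and concern the range \eqref{range}. We make no claim about short waves or about the nonlinear stage.
\end{itemize}

\section{Sketch of the proof}

In Lemma \ref{lem:ray} we use a factorization from the treatment of the Rayleigh equation by Wei, Zhang and Zhao \cite{WZZ}. For a shear flow $u(y)$ and wave speed $c$, they write the solution as $\phi=(u-c)\phi_1$. At wave number zero the quotient $\phi_1$ is constant, and in general it is a constant plus an integral term that can be estimated uniformly. Eigenvalues are then the zeros of one Wronskian.

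For an array there is no separation of variables, and the analogue of $u-c$ is the operator $\la+L$, where
\[
L\xi=U\cdot\na\xi-\xi\cdot\na U .
\]
The quotient $\xi=(\la+L)^{-1}v$ is the Lagrangian displacement \cite{FR}. In Section 3 we reduce \eqref{lin} to an equation $(\la+L)\xi=v[\xi]$ on the cores. For one radial core and $k=\la=0$, constant vectors solve this equation. In Section 4 the factorization shows that they are the only solutions with zero angular mean.

The main step, in Sections 5 and 6, is to show that $\xi$ stays close to a constant on each core. The difficulty is the angular mean of $\xi$. On this part $(\la+L)^{-1}$ can be as large as $d^4$, and the infinitely many axisymmetric waves of a core have frequencies accumulating at zero. They cannot be handled by a Neumann series. We control them by an exact identity, which is a form of Rayleigh's criterion on the true streamlines of the array.

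The eigenvalues are the zeros of the determinant of a bordered (Grushin) problem \cite{SZ}, which we compute in Section 7. The deformation of the cores has the same order $d^{-2}$ as the growth rate, but we never need to calculate it. Its effect is removed by the antisymmetry of the planar Biot--Savart kernel, as in the point vortex limit \cite{MP}. Section 8 studies the matrix $\cM$ for pairs. The appendix constructs the steady pairs and the coordinates.

\section{Spectrum of the linearized operator}

From now on $\om$ is a thin array, $k$ satisfies \eqref{range}, and $d$ is large. Constants depend only on $A$ and on the data in Definition \ref{def:array}. We write
\[
\delta=d^{-2}\log d,\qquad \Gamma_j=\int\om_j\,dx=2\pi\gamma_j+O(d^{-2}),\qquad u_j=\na^\perp\cN\om_j .
\]

\subsection{Coordinates in the cores}
The angular velocity of the $j$-th core is
\[
\Om_j^0(r)=r^{-2}\int_0^r\om_j^0(t)\,t\,dt .
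\]
It has the sign of $\gamma_j$, never vanishes, and satisfies $r(\Om_j^0)'=\om_j^0-2\Om_j^0$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:coord}
There is a smooth area-preserving embedding $\Phi_j$ of $\overline{B_2}$ such that the pull-back of $U$ is $\Om_j(|y|)y^\perp$, the function $\hat\om_j=\om\circ\Phi_j$ is radial, and
\[
\|\Phi_j-p_j-\mathrm{id}\|_{C^1}+\|\Om_j-\Om_j^0\|_{C^1}+\|\hat\om_j-\om_j^0\|_{C^1}\le Cd^{-2}.
\]
\end{lemma}

Let $D_j=\Phi_j(B_2)$, $D=\bigcup_jD_j$, and
\[
\cX=H(\dv;D)=\{\xi\in L^2(D;\C^2):\dv\xi\in L^2(D)\}.
\]
The pull-back $\Phi_j^*\xi=(\na\Phi_j)^{-1}\xi\circ\Phi_j$ respects the divergence, the Lie bracket, and the product $\xi^\perp\cdot\xi'$.

A field on $B_2$ has \emph{mode} $m$ if its polar components $\xi_r,\xi_\theta$ are proportional to $e^{im\theta}$. Different modes are orthogonal in $H(\dv;B_2)$. Let $\Pi$ be the projection on mode $0$, and let $\cX^{\ne}\subset H(\dv;B_2)$ be its kernel. Through the maps $\Phi_j$, we also let $\Pi$ act on $\cX$.

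In the coordinates $y$, the operator $L$ acts on mode $m$ by $L\xi=im\Om_j\xi-(\xi\cdot\na\Om_j)y^\perp$. Hence on this mode
\begin{equation}\label{res}
(\la+L)^{-1}g=\frac{g}{\la+im\Om_j}+\frac{(g\cdot\na\Om_j)\,y^\perp}{(\la+im\Om_j)^2},
\qquad
\dv(\la+L)^{-1}g=\frac{\dv g}{\la+im\Om_j}.
\end{equation}
So for $\re\la>0$, $\la+L$ is injective on $L^2(D)$, and its inverse is bounded on $\cX$ and holomorphic in $\la$. Let $L_j^0$ be the operator $L$ for the field $\Om_j^0y^\perp$. By \eqref{res}, it has a bounded inverse on $\cX^{\ne}$, and
\begin{equation}\label{resclose}
\|(\la+L)^{-1}-(L_j^0)^{-1}\|_{\cX^{\ne}\to\cX^{\ne}}\le Cd^{-2}\qquad\text{for }|\la|\le Ad^{-2}.
\end{equation}

\subsection{The equation for the displacement}
Let $G_k=\frac1{2\pi}K_0(k|x|)$ be the fundamental solution of $k^2-\Delta$, and let $G_0=-\frac1{2\pi}\log|x|$. For a compactly supported field $a\in L^2(\R^2)$, put
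\[
\varphi=-G_k*\dv a,\qquad P_ka=a-\na\varphi=a+\na^2G_k*a .
\]
Then $P_0a=\na^\perp\cN\curl a$, and for $k>0$
\begin{equation}\label{Pk}
\curl P_ka=\curl a,\quad \dv P_ka=-k^2\varphi,\quad
\int P_ka\cdot\bar a\,dx=\|P_ka\|_{L^2}^2+k^2\|\varphi\|_{L^2}^2 .
\end{equation}
The field $e^{ikz}(P_ka,-ik\varphi)$ is divergence free, and it differs from $e^{ikz}(a,0)$ by a gradient. It is therefore the velocity of the vorticity
\begin{equation}\label{eta}
\eta=(ikb,-\dv b),\qquad b=a^\perp .
\end{equation}
For $\xi\in\cX$ we take $b=\om\xi$ and $a=-\om\xi^\perp$, and we write $v[\xi]=P_ka$ and $\varphi[\xi]=\varphi$. Since $\curl a=-\dv b\in L^2$, \eqref{Pk} shows that $v[\xi]$ and its divergence lie in $H^1$. Thus $\xi\mapsto v[\xi]|_D$ is compact on $\cX$. It also commutes with complex conjugation.

\begin{lemma}\label{lem:red}
Let $\re\la>0$. Formula \eqref{eta} with $b=\om\xi$ is a bijection from the solutions $\xi\in\cX$ of
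\begin{equation}\label{disp}
(\la+L)\xi=v[\xi]\quad\text{in }D
\end{equation}
to the $L^2$ solutions of \eqref{lin} supported in $\supp\om$. These solutions are smooth.
\end{lemma}

\begin{proof}
The third equation of \eqref{lin} says that $\eta$ has the form \eqref{eta}. The first then reads $(\la+L)b=\om v$. The second follows by taking the divergence, since $\dv Lb=U\cdot\na\dv b$.

Multiplication by $\om$ commutes with $L$. So a solution of \eqref{disp} gives a solution $b=\om\xi$. If $b=0$, then $v=0$ and $\xi=0$. Conversely, given $b$, put $\xi=(\la+L)^{-1}v$ in $D$. Then $(\la+L)(b-\om\xi)=0$, so $b=\om\xi$.

In the coordinates $y$, the flow of $U$ is a rotation by the angle $t\Om_j(|y|)$. Its derivatives grow polynomially in $t$. As $(\la+L)^{-1}$ is the Laplace transform of the push-forward by this flow, it preserves every space $H^i(D)$, and so does $(\la+U\cdot\na)^{-1}$. If $\xi$ and $\dv\xi$ lie in $H^i$, then $v[\xi]$ and $\dv v[\xi]$ lie in $H^{i+1}$. Smoothness follows by induction.
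\end{proof}

\section{The homogeneous Rayleigh equation}

This section concerns a single radial core, and we drop the index $j$. Let $W=(\om^0)'/(r\Om^0)$, which is a smooth function on $\R^2$ supported in $\overline{B_1}$.

\begin{lemma}\label{lem:ray}
Let $m\ne0$. Suppose that $\psi=\phi(r)e^{im\theta}$ is smooth on $\R^2$, tends to zero at infinity, and solves $\Delta\psi=W\psi$. Then $\phi=0$ if $|m|\ge2$, and $\phi$ is a multiple of $r\Om^0$ if $|m|=1$.
\end{lemma}

\begin{proof}
Put $u=r\Om^0$. Since $\pa_1\cN\om^0=u\cos\theta$, the function $u$ solves the equation for $|m|=1$; this solution is classical \cite{MT}. Writing $\phi=u\phi_1$ as in \cite{WZZ}, we obtain
\[
(ru^2\phi_1')'=(m^2-1)\,r^{-1}u^2\phi_1 .
\]
Near $r=0$, both $\phi_1$ and $\phi_1'$ are bounded. For $r\ge1$ we have $u=\gamma/r$ and $\phi_1=Cr^{1-|m|}$. So we may multiply by $\bar\phi_1$ and integrate without boundary terms:
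\[
\int_0^\infty\big(r|\phi_1'|^2+(m^2-1)r^{-1}|\phi_1|^2\big)u^2\,dr=0 .
\]
The lemma follows.
\end{proof}

On $H(\dv;B_2)$ define
\[
\cK\xi=-\na^\perp\cN\dv(\om^0\xi),\qquad \cS\xi=-\cN\dv(\om^0\xi^\perp).
\]
These are $v[\xi]$ and $\varphi[\xi]$ for a single core at $k=0$. Both commute with rotations. We will also use the following identity, valid for any $\om\in C_c^\infty$ and any compactly supported $b\in H(\dv)$:
\begin{equation}\label{cancel}
\int b\cdot\na\big(\na^\perp\cN\om\big)\,dx+\int\om\,P_0(-b^\perp)\,dx=0 .
\end{equation}
Indeed, with $\zeta=-\dv b$ the two terms are $\int\zeta\,\na^\perp\cN\om$ and $\int\om\,\na^\perp\cN\zeta$, and the kernel of $\na^\perp\cN$ is odd.

\begin{proposition}\label{prop:model}
The map
\[
\mathcal G(\xi,f)=\Big(\xi-(L^0)^{-1}(\cK\xi-f),\ \int\om^0\xi\,dy\Big)
\]
is an isomorphism of $\cX^{\ne}\times\C^2$. For a constant vector $X$, we have $\mathcal G(X,0)=(0,2\pi\gamma X)$.
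\end{proposition}

\begin{proof}
The last claim holds because $L^0X=-X\cdot\na(\na^\perp\cN\om^0)=\cK X$. Since $\cK$ is compact, $\mathcal G$ is Fredholm of index zero. It remains to prove injectivity.

Suppose that $L^0\xi=\cK\xi-f$ and $\int\om^0\xi=0$. Multiplying by $\om^0$, integrating, and using \eqref{cancel}, we get $f=0$. Taking the divergence gives $\Om^0\pa_\theta\dv\xi=0$. As $\Pi\xi=0$, this means $\dv\xi=0$.

Let $\psi=-\cN\dv(\om^0\xi)$, so that $\Delta\psi=-(\om^0)'\xi_r$. The radial component of the equation is $\Om^0\pa_\theta\xi_r=-r^{-1}\pa_\theta\psi$. Therefore $\psi=-r\Om^0\xi_r$ in $B_2$, and $\Delta\psi=W\psi$ in $\R^2$. By Lemma \ref{lem:ray}, $\xi_r$ is a combination of $e^{\pm i\theta}$ with constant coefficients. Since $\dv\xi=0$ and $\Pi\xi=0$, the field $\xi$ is a constant vector. It vanishes because $\int\om^0\xi=0$.
\end{proof}

\section{Uniform estimates for the Biot--Savart law}

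The standard expansions of $K_0$ give
\begin{align}
|\na^iG_k(x)|&\le C|x|^{-i}&&(1\le i\le4),\label{G1}\\
|\na(G_k-G_0)(x)|+|\na^2(G_k-G_0)(x)|&\le Ck^2\big(|\log k|+|\log|x||\big)&&(|x|\le6).\label{G2}
\end{align}
Note that $k^2|\log k|\le C\delta$.

\begin{lemma}\label{lem:BS}
For every $\xi\in\cX$,
\begin{align*}
\|\Phi_j^*v[\xi]-\cK_j\Phi_j^*\xi\|_{H(\dv;B_2)}&\le C\delta\|\xi\|_{\cX},\\
\|\varphi[\xi]\circ\Phi_j-\cS_j\Phi_j^*\xi\|_{L^2(B_2)}&\le Cd^{-1}\|\xi\|_{\cX}.
\end{align*}
\end{lemma}

\begin{proof}
Let $a_l=-\om_l\xi^\perp$, and normalize $\|\xi\|_\cX=1$. By \eqref{G1}, a core $l\ne j$ contributes $O(d^{-2})$ to $v[\xi]$ and $O(d^{-1})$ to $\varphi[\xi]$ on $D_j$. By \eqref{G2}, replacing $G_k$ by $G_0$ in the contribution of $a_j$ costs $O(\delta)$. Thus, in $L^2(D_j)$,
\[
v[\xi]=\na^\perp\cN\curl a_j+O(\delta),\qquad \varphi[\xi]=\cN\dv a_j+O(d^{-1}).
\]
We now change variables. By Lemma \ref{lem:coord}, the following hold in $L^2(B_2)$:
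\[
(\curl a_j)\circ\Phi_j=-\dv(\om_j^0\Phi_j^*\xi)+O(d^{-2}),\qquad
a_j\circ\Phi_j=-\om_j^0(\Phi_j^*\xi)^\perp+O(d^{-2}).
\]
The same lemma gives
\[
\big|\na G_0(\Phi_j(y)-\Phi_j(y'))-\na G_0(y-y')\big|\le Cd^{-2}|y-y'|^{-1}.
\]
Schur's test yields both estimates in $L^2$. Finally, $\dv\cK_j=0$, while $\dv v[\xi]=-k^2\varphi[\xi]=O(k^2)$ in $L^2(D_j)$.
\end{proof}

The next lemma is the form of Rayleigh's criterion that we need. Put
\[
E(\xi)^2=\|v[\xi]\|_{L^2(\R^2)}^2+k^2\|\varphi[\xi]\|_{L^2(\R^2)}^2,\qquad
\mathfrak s(g,\xi)=\int_D\om\,g^\perp\cdot\bar\xi\,dx .
\]
With $a=-\om\xi^\perp$, we have $\mathfrak s(g,\xi)=\int g\cdot\bar a$. Hence $\mathfrak s(v[\xi],\xi)=E(\xi)^2$ by \eqref{Pk}. Also, $\mathfrak s(\xi,\xi)$ is purely imaginary, and $\mathfrak s(\Pi g,\xi)=\mathfrak s(g,\Pi\xi)$.

\begin{lemma}\label{lem:mean}
Let $d^2\la\in\Sigma_A$. Suppose that $\xi,g\in\cX$ satisfy $\Pi\xi=\xi$, $\Pi g=g$, and
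\[
(\la+L)\xi=\Pi v[\xi]+g .
\]
Then
\[
E(\xi)\le C\big(\|g\|_{L^2(D)}+k^{-1}\|\dv g\|_{L^2(D)}\big).
\]
\end{lemma}

\begin{proof}
Write $E=E(\xi)$, and let $\xi_r$ denote the radial component of $\Phi_j^*\xi$.

{\bf Step 1.} An identity. On mode $0$ we have $L\xi=-r\Om_j'\xi_re_\theta$. Pairing the equation with $\xi$ gives
\[
\la\,\mathfrak s(\xi,\xi)+I=E^2+\mathfrak s(g,\xi),\qquad
I=\sum_j\int_{B_2}\hat\om_j\,r\Om_j'\,|\xi_r|^2dy .
\]
Multiply by $\bar\la$ and take the real part. The first term drops out, and we find
\begin{equation}\label{ident}
|E^2-I|\le\frac{|\la|}{\re\la}|\mathfrak s(g,\xi)|\le A|\mathfrak s(g,\xi)| .
\end{equation}

{\bf Step 2.} Coercivity. By Lemma \ref{lem:coord}, $r\Om_j'=\hat\om_j-2\Om_j^0+O(d^{-2})$. The functions $\hat\om_j$ and $\Om_j^0$ have the same sign, and $|\Om_j^0|$ is bounded below on $B_2$. So there are $c_1>0$ and $c_2\in(0,1)$ such that
\[
\hat\om_j\,r\Om_j'\le\hat\om_j^2-c_1|\hat\om_j|\le(1-c_2)\hat\om_j^2 .
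\]
Since $\curl v[\xi]=-\dv(\om\xi)$, the circulation of $v[\xi]$ around $\Phi_j(\pa B_r)$ equals $-2\pi r\hat\om_j\xi_r$. The Cauchy--Schwarz inequality on this curve, integrated in $r$, gives
\[
\int_{B_2}\hat\om_j^2|\xi_r|^2dy\le(1+Cd^{-2})\int_{D_j}|v[\xi]|^2dx .
\]
Summing over $j$, we obtain $I\le(1-c_2/2)E^2$.

{\bf Step 3.} The source. Let $\vartheta\in C_c^\infty(D)$ be equal to $1$ on $\supp\om$ and radial in the coordinates $y$. Since $a=v[\xi]+\na\varphi[\xi]$, an integration by parts gives
\[
|\mathfrak s(g,\xi)|=\Big|\int\vartheta g\cdot\bar a\,dx\Big|
\le E\big(\|\vartheta g\|_{L^2}+k^{-1}\|\dv(\vartheta g)\|_{L^2}\big).
\]
As $g$ has mode $0$, its radial component is $r^{-1}\int_0^r(\dv g)\,t\,dt$. Hence $\|\dv(\vartheta g)\|_{L^2}\le C\|\dv g\|_{L^2}$. The lemma now follows from \eqref{ident} and Step 2.
\end{proof}

\section{The inhomogeneous Rayleigh system}

Given $X\in(\C^2)^n$, we look for $\xi\in\cX$ and $f\in(\C^2)^n$ such that
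\begin{equation}\label{grushin}
(\la+L)\xi=v[\xi]-f_j\quad\text{in }D_j,\qquad \int\om_j\xi\,dx=\Gamma_jX_j\qquad(1\le j\le n).
\end{equation}
We regard $f$ as a locally constant field on $D$. Put $\mu=\delta/k$. By \eqref{range}, $\delta\le\mu\le d^{-2/3}\log d$.

\begin{proposition}\label{prop:inhom}
For $d^2\la\in\Sigma_A$, problem \eqref{grushin} has a unique solution. It is linear in $X$ and holomorphic in $\la$. For every scalar function $h\in C^1(\overline{B_3(p_j)})$,
\begin{equation}\label{weak}
\Big|\int h\,\om_j\xi\,dx-\Big(\int h(p_j+y)\,\om_j^0(y)\,dy\Big)X_j\Big|\le C\mu\|h\|_{C^1}|X| .
\end{equation}
\end{proposition}

\begin{proof}
We first estimate an arbitrary solution. Write
\[
\xi^\circ=\Pi\xi,\qquad \xi^{\ne}=\xi-\xi^\circ,\qquad E=E(\xi^\circ),\qquad Z=\|\xi^{\ne}\|_\cX+|f| .
\]

{\bf Step 1.} The mean part. The field $\xi^\circ$ satisfies the equation of Lemma \ref{lem:mean} with $g=\Pi(v[\xi^{\ne}]-f)$. The operators $\cK_j$ and $\cS_j$ commute with rotations, so $\cK_j\Phi_j^*\xi^{\ne}$ and $\cS_j\Phi_j^*\xi^{\ne}$ have no mode $0$. Moreover, $\Phi_j^*f_j$ is divergence free and equals $f_j+O(d^{-2}|f_j|)$, and a constant vector has no mode $0$. Lemma \ref{lem:BS} therefore gives
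\[
\|g\|_{L^2}\le C\delta Z,\qquad
\|\dv g\|_{L^2}=k^2\|\Pi\varphi[\xi^{\ne}]\|_{L^2}\le Ck^2d^{-1}Z .
\]
Since $k/d\le C\delta$, Lemma \ref{lem:mean} yields
\begin{equation}\label{Ebound}
E\le C\delta Z .
\end{equation}
By \eqref{Pk}, $\|v[\xi^\circ]\|_\cX\le CE$. Next, use $-\om(\xi^\circ)^\perp=v[\xi^\circ]+\na\varphi[\xi^\circ]$, insert a cut-off, and integrate by parts. This gives
\begin{equation}\label{meanweak}
\Big|\int h\,\om_j\xi^\circ dx\Big|\le Ck^{-1}E\|h\|_{C^1}\le C\mu Z\|h\|_{C^1}.
\end{equation}

{\bf Step 2.} The other modes. We have
\[
\xi^{\ne}=(\la+L)^{-1}(1-\Pi)\big(v[\xi^{\ne}]+v[\xi^\circ]-f\big).
\]
Put $\xi^{(j)}=\Phi_j^*\xi^{\ne}$. By \eqref{resclose}, Lemma \ref{lem:BS} and \eqref{Ebound},
\[
\|\xi^{(j)}-(L_j^0)^{-1}(\cK_j\xi^{(j)}-f_j)\|_{H(\dv;B_2)}\le C\delta Z .
\]
Lemma \ref{lem:coord} and \eqref{meanweak} give
\begin{equation}\label{weak2}
\Big|\int h\,\om_j\xi\,dx-\int h(p_j+y)\,\om_j^0\xi^{(j)}dy\Big|\le C\mu Z\|h\|_{C^1}.
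\end{equation}
Taking $h=1$, we see that $\mathcal G_j(\xi^{(j)}-X_j,f_j)=O(\mu Z+d^{-2}|X|)$. Proposition \ref{prop:model} then implies
\[
\|\xi^{(j)}-X_j\|_{H(\dv;B_2)}+|f_j|\le C(\mu Z+d^{-2}|X|).
\]
Since $\mu\to0$, we conclude that $Z\le C|X|$ and that $\|\xi^{(j)}-X_j\|_{L^2}\le C\mu|X|$. Together with \eqref{weak2}, this proves \eqref{weak}.

{\bf Step 3.} Existence. If $X=0$, then $Z=0$ and $E=0$. Hence $v[\xi]=0$ and $f=0$, so $\xi=0$. The map
\[
(\xi,f)\longmapsto\Big(\xi-(\la+L)^{-1}(v[\xi]-f),\ \Big(\int\om_j\xi\,dx\Big)_{1\le j\le n}\Big)
\]
is thus injective on $\cX\times(\C^2)^n$. It is a compact perturbation of the identity and is holomorphic in $\la$. So it has a holomorphic inverse.
\end{proof}

\section{The dispersion relation}

We now prove Theorem \ref{thm:array}. Let $\sigma=d^2\la$, let $(\xi,f)$ solve \eqref{grushin}, and define $\cR(\sigma)$ by
\begin{equation}\label{Rdef}
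d^2f=(\cM+\cR(\sigma)-\sigma)X .
\end{equation}
By Proposition \ref{prop:inhom}, $\cR$ is holomorphic, and uniqueness gives $\cR(\bar\sigma)=\overline{\cR(\sigma)}$. The solutions of \eqref{disp} are exactly the solutions of \eqref{grushin} with $f=0$. In view of Lemma \ref{lem:red}, it remains only to bound $\cR$.

Let $b_j=\om_j\xi$ and $a_j=-b_j^\perp$. Multiply \eqref{grushin} by $\om_j$ and integrate. Since $U\cdot\na\om_j=0$, we get
\[
\Gamma_j(f_j+\la X_j)=\int b_j\cdot\na U\,dx+\int\om_j\,v[\xi]\,dx .
\]
Insert $U=\sum_lu_l-c-\varpi x^\perp$ and $v[\xi]=\sum_lP_ka_l$, and use \eqref{cancel}. The result is the exact formula
\begin{equation}\label{moment}
\begin{aligned}
\Gamma_j(f_j+\la X_j)={}&-\varpi\Gamma_jX_j^\perp+\int\om_j(P_k-P_0)a_j\,dx\\
&+\sum_{l\ne j}\Big(\int b_j\cdot\na u_l\,dx+\int\om_jP_ka_l\,dx\Big).
\end{aligned}
\end{equation}

{\bf Step 1.} Self-induction. The second term on the right equals $\int Ha_j\,dx$, where
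\[
H=\na^2(G_k-G_0)*\om_j .
\]
By \eqref{G2}, $\|H\|_{C^1}\le Ck^2|\log k|$ on $B_3(p_j)$. Replacing $\om_j$ by $\om_j^0(\cdot-p_j)$ changes $H$ by $O(d^{-2}k^2|\log k|)$. So \eqref{weak} gives
\[
\int Ha_j\,dx=-\Big(\iint\om_j^0(y)\,\na^2(G_k-G_0)(y-y')\,\om_j^0(y')\,dydy'\Big)X_j^\perp+O(\mu k^2|\log k|)|X| .
\]
The error is $O(d^{-3}\log^2d)|X|$. The matrix in parentheses commutes with rotations and is symmetric, so it is half its trace times the identity. Since $\Delta(G_k-G_0)=k^2G_k$, this scalar is
\[
\frac{k^2}2\iint G_k(y-y')\,\om_j^0(y)\om_j^0(y')\,dydy'
=\pi\gamma_j^2k^2\Big(\log\frac2k-C_E-\ell_j\Big)+O(k^4|\log k|).
\]
Therefore
\[
\int\om_j(P_k-P_0)a_j\,dx=-\Gamma_jd^{-2}\gamma_js_jX_j^\perp+O(d^{-3}\log^2d)|X| .
\]

{\bf Step 2.} Interaction. Let $l\ne j$. By \eqref{G1}, the following hold with errors measured in $C^1$:
\begin{align*}
\na u_l(x)&=\gamma_l\,\na\na^\perp\log|\cdot|\,(p_j-p_l)+O(d^{-3})&&\text{for }x\in B_3(p_j),\\
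\int\om_j(x)\na^2G_k(x-x')\,dx&=\Gamma_j\na^2G_k(p_j-p_l)+O(d^{-3})&&\text{for }x'\in B_3(p_l).
\end{align*}
We have $P_ka_l=\na^2G_k*a_l$ on $D_j$. Also $\int b_j=\Gamma_jX_j$ and $\int a_l=-\Gamma_lX_l^\perp$. Using \eqref{weak} for the errors, we obtain
\begin{align*}
\int b_j\cdot\na u_l\,dx&=\Gamma_jd^{-2}\gamma_l\big(\na^2\log|q|\,X_j\big)^\perp+O(d^{-3})|X|,\\
\int\om_jP_ka_l\,dx&=-\Gamma_jd^{-2}\gamma_l\,\na^2\big(K_0(\kappa|q|)\big)X_l^\perp+O(d^{-3})|X|,
\end{align*}
where $q=q_j-q_l$.

Substituting both steps in \eqref{moment} and comparing with \eqref{M}, we find
\[
d^2f+\sigma X=\cM X+O(\epsilon_d)|X| .
\]
This completes the proof of Theorem \ref{thm:array}.\qed

\section{Proof of Theorem \ref{thm:crow} and Corollary \ref{cor:pair}}

\subsection{The matrix of a pair}
Multiplying $U\cdot\na\om_j=0$ by $x$ and integrating gives $\int\om_jU=0$. Since $\int\om_ju_j=0$, we have
\begin{equation}\label{balance}
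\int\om_j(U-u_j)\,dx=0 .
\end{equation}
For a thin pair, this reads
\[
c+\varpi p_1^\perp=\gamma_2d^{-1}e_2+O(d^{-2}),\qquad
c+\varpi p_2^\perp=-\gamma_1d^{-1}e_2+O(d^{-2}).
\]
Hence $d^2\varpi=\gamma_1+\gamma_2+O(d^{-1})$. At $q=\pm e_1$,
\[
\na^2\log|q|=\operatorname{diag}(-1,1),\qquad \na^2\big(K_0(\kappa|q|)\big)=\operatorname{diag}(\chi_2,-\chi_1).
\]
Write $X_j=(\mathsf x_j,\mathsf y_j)$, and let $l$ be the index different from $j$. Up to an error $O(d^{-1})$, which vanishes for a Crow pair,
\begin{equation}\label{pairM}
(\cM X)_j=\Big(\gamma_j(1+s_j)\mathsf y_j+\gamma_l\chi_2\mathsf y_l,\ \
-\big(\gamma_j(1+s_j)+2\gamma_l\big)\mathsf x_j+\gamma_l\chi_1\mathsf x_l\Big).
\end{equation}
Uniformly for $0<\kappa\le A$, we have
\begin{equation}\label{bessel}
\begin{gathered}
\chi_1=1+\tfrac12\kappa^2\log\kappa+O(\kappa^2),\qquad
\chi_2=1-\tfrac12\kappa^2\log\kappa+O(\kappa^2),\\
s_j=\tfrac12\kappa^2(\log d-\log\kappa)+O(\kappa^2).
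\end{gathered}
\end{equation}

\subsection{Crow pairs}
Let $R$ be the reflection $x_1\mapsto-x_1$, and choose $\Phi_2(y)=R\Phi_1(Ry)$. Problem \eqref{grushin} is invariant under $\xi\mapsto R\xi(R\,\cdot)$. By uniqueness, $\cR$ preserves the symmetric subspace $X_2=RX_1$ and the antisymmetric subspace $X_2=-RX_1$. By \eqref{pairM} with $\gamma_1=-\gamma_2=1$, the matrix $\cM$ acts on these subspaces by
\[
\begin{pmatrix}0&\alpha\\ \beta&0\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}0&\alpha'\\ \beta'&0\end{pmatrix},\qquad
\alpha'=1+\chi_2+s_1,\quad\beta'=1-\chi_1-s_1 .
\]
The determinant in Theorem \ref{thm:array} therefore factors as $\Delta_S\Delta_A$, where
\begin{align*}
\Delta_S(\sigma)&=\sigma^2-\alpha\beta+O\big(\epsilon_d(1+|\alpha|+|\beta|)\big),\\
\Delta_A(\sigma)&=\sigma^2-\alpha'\beta'+O\big(\epsilon_d(1+|\alpha'|+|\beta'|)\big).
\end{align*}
By \eqref{bessel}, both $\alpha$ and $-\beta'$ equal $\frac12\kappa^2\log d+O(\kappa^2)$. Since $\kappa\ge d^{-1/3}$, they are positive and much larger than $\epsilon_d$. We also note that
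\begin{equation}\label{sector}
|\sigma^2+t|\ge t/C\qquad\text{for }\sigma\in\Sigma_A,\ t\ge0 .
\end{equation}
As $\alpha'\ge1$ and $|\beta'|\le C\alpha'$, it follows that $\Delta_A$ has no zero in $\Sigma_A$.

Suppose that $\beta\le-C_0\epsilon_d$. Then $s_1>1$, so $\kappa^2\log d\ge1/C$. Hence $\alpha\ge1/C$ and $|\beta|\le C\alpha$. By \eqref{sector}, $\Delta_S$ has no zero if $C_0$ is large. This proves part 2.

Suppose that $\beta\ge C_0\epsilon_d$. Then $s_1\le C$, so $\kappa^2\le C/\log d$. It follows that $\alpha+\beta=2-\kappa^2K_0(\kappa)$ lies in $[1,2]$. Hence
\[
\tfrac12C_0\epsilon_d\le\alpha\beta\le1,\qquad |\Delta_S(\sigma)-\sigma^2+\alpha\beta|\le C_1\epsilon_d ,
\]
with $C_1$ independent of $C_0$. Take $C_0\ge8C_1$. The set
\[
\{\sigma:\ \re\sigma>0,\ |\sigma^2-\alpha\beta|\le2C_1\epsilon_d\}
\]
is then a compact subset of $\Sigma_A$, and its interior contains every zero of $\Delta_S$. By Rouch\'e's theorem in the variable $\sigma^2$, there is exactly one zero, and it is simple. It is real because $\Delta_S(\bar\sigma)=\overline{\Delta_S(\sigma)}$. The kernel is one-dimensional and lies in the symmetric subspace. This proves part 1.

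If $k=\tau/(d\sqrt{\log d})$, then \eqref{bessel} gives $\alpha\to\tau^2/2$ and $\beta\to2-\tau^2/2$. This proves part 3.\qed

\subsection{General pairs}
Suppose that $\kappa\to0$ and $s_1,s_2\to s$. By \eqref{pairM}, $\cM$ tends to the map $(\mathsf x,\mathsf y)\mapsto(\mathsf A\mathsf y,-\mathsf B\mathsf x)$, where
\[
\mathsf A=\begin{pmatrix}\gamma_1(1+s)&\gamma_2\\ \gamma_1&\gamma_2(1+s)\end{pmatrix},\qquad
\mathsf B=\begin{pmatrix}\gamma_1(1+s)+2\gamma_2&-\gamma_2\\ -\gamma_1&\gamma_2(1+s)+2\gamma_1\end{pmatrix}.
\]
Its characteristic polynomial is $\det(\sigma^2+\mathsf{AB})$, and
\[
\det\mathsf A=\gamma_1\gamma_2\,s(2+s),\qquad\det\mathsf B=Q(s).
\]

In part 1 of the corollary, $s=\tau^2/2$ and $\det\mathsf{AB}<0$. So the limit matrix has a simple positive eigenvalue. Choose $A$ larger than this eigenvalue. By Theorem \ref{thm:array} and Hurwitz's theorem, the perturbed determinant has exactly one zero nearby. That zero is real by conjugation symmetry.

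For part 2, enlarge $A$ so that $\mathcal C\subset\Sigma_A$. Suppose that eigenvalues exist along a sequence $d\to\infty$, and let $\mathsf D=\operatorname{diag}(\gamma_1,\gamma_2)$. If $s_1\to\infty$ along a subsequence, then $\cM/s_1$ tends to the invertible map $(\mathsf x,\mathsf y)\mapsto(\mathsf D\mathsf y,-\mathsf D\mathsf x)$. This contradicts Theorem \ref{thm:array}.

Otherwise we may assume that $s_1\to s\ge0$. Then $\kappa\to0$ and $s_2\to s$. For $s>0$, the matrices $\mathsf{DA}$ and $\mathsf{DB}$ are symmetric and positive definite. The flow of the limit matrix conserves $\mathsf x\cdot\mathsf{DB}\mathsf x+\mathsf y\cdot\mathsf{DA}\mathsf y$, so its spectrum is imaginary. By continuity the same is true for $s=0$. This again contradicts Theorem \ref{thm:array}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:coord}}
This is a quantitative version of the isochore Morse lemma \cite{CV}. We drop the index $j$ and put the origin at $p_j$. On $B_4$, the derivatives of $U-u_j$ are $O(d^{-2})$. By \eqref{balance}, whose derivation holds for any array, $U-u_j$ itself is $O(d^{-2})$. So $U=\na^\perp\Psi$, where
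\[
\|\Psi-\Psi^0\|_{C^6(B_4)}\le Cd^{-2},\qquad\Psi^0=\cN\om^0 .
\]
The critical point of $\Psi^0$ is nondegenerate. After a translation of size $O(d^{-2})$ and a change of constant, we may assume that $\na\Psi(0)=0$ and $\Psi(0)=\Psi^0(0)$.

Let $\Psi_t=\Psi^0+t(\Psi-\Psi^0)$ for $0\le t\le1$. Taylor's formula gives
\[
\Psi-\Psi^0=y\cdot\mathsf Q(y)y,\qquad \na\Psi_t=\mathsf H_t(y)y,\qquad \mathsf H_t(y)=\int_0^1\na^2\Psi_t(\rho y)\,d\rho ,
\]
with $\mathsf Q=O(d^{-2})$ in $C^4$. The eigenvalues of $\mathsf H_0$ are $\Om^0(r)$ and $\int_0^1\Om^0(\rho r)\,d\rho$, so $\mathsf H_t$ is invertible. Let $F_t$ be the flow of the field $-\mathsf H_t^{-1}\mathsf Qy$. Then $\frac d{dt}(\Psi_t\circ F_t)=0$, and hence $\Psi\circ F_1=\Psi^0$ on $B_3$.

The pull-back of $U$ by $F_1$ is $J^{-1}\Om^0y^\perp$, where $J=\det\na F_1=1+O(d^{-2})$ in $C^3$. Let $\langle J\rangle$ be the angular mean of $J$, and define
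\[
h(r,\theta)=\frac1{2\pi}\int_0^{2\pi}t\,\Big(\frac J{\langle J\rangle}-1\Big)(r,\theta+t)\,dt,\qquad
\tilde r^{\,2}=2\int_0^r\langle J\rangle(t)\,t\,dt,\qquad\tilde\theta=\theta+h .
\]
The functions $h$ and $\tilde r/r$ are smooth in $y$, and $1+\pa_\theta h=J/\langle J\rangle$. So $(\tilde r,\tilde\theta)$ are the polar coordinates of a smooth change of variables, which is $O(d^{-2})$-close to the identity in $C^3$.

In these coordinates the area form is $\tilde r\,d\tilde r\,d\tilde\theta$, and $U=(\Om^0/\langle J\rangle)\,\pa_{\tilde\theta}$. This defines $\Phi$ and $\Om$. Finally, $U\cdot\na\om=0$ forces $\om\circ\Phi$ to be radial.\qed

\subsection{Existence of thin pairs}
Steady pairs with particular cores are well known; see for instance \cite{SV}. We need arbitrary cores, with the bounds of Definition \ref{def:array}.

\begin{proposition}\label{prop:exist}
Any two cores $\om_1^0,\om_2^0$ are the cores of a thin pair. If $\om_2^0=-\om_1^0$ and $\gamma_1=1$, it can be chosen to be a Crow pair.
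\end{proposition}

\begin{proof}
Let $\Psi_j^0=\cN\om_j^0$. Both $\Psi_j^0$ and $\om_j^0$ are smooth functions of $r^2$, and $d\Psi_j^0/d(r^2)=\Om_j^0/2\ne0$. Thus $\om_j^0=F_j(\Psi_j^0)$ for a smooth function $F_j$, which we may choose with $\gamma_jF_j\ge0$. Note that $F_j'(\Psi_j^0)=W_j$.

Let $\mathcal H$ be the space of functions in $H^8(B_2)$ that are even in $y_2$. Fix $\vartheta\in C_c^\infty(B_2)$, radial and equal to $1$ on $B_{3/2}$. For $\Psi_j\in\mathcal H$ close to $\Psi_j^0$, put $\tilde\om_j=\vartheta F_j(\Psi_j)$. This function equals $F_j(\Psi_j)$ and is supported in $B_{3/2}$. Set
\[
\om=\sum_j\tilde\om_j(\cdot-p_j),\qquad \Gamma_j=\int\tilde\om_j\,dy,\qquad c=c_0e_2 .
\]
Then \eqref{steady} holds if, on each $B_2(p_j)$, the function $\Psi_j(x-p_j)$ differs from $\cN\om-c_0x_1-\frac\varpi2|x|^2$ by a constant.

Put $\varepsilon=1/d$ and expand $\log|{\pm de_1}+y-y'|$. The condition becomes
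\begin{equation}\label{ift}
\Psi_j-\cN\tilde\om_j-\mu_jy_1-\nu_j=\varepsilon^2T_j^\varepsilon\tilde\om_l-\tfrac12\varpi|y|^2\qquad(l\ne j).
\end{equation}
Here the $\nu_j$ are free constants, $T_j^\varepsilon$ is an integral operator whose kernel is smooth in $(y,y',\varepsilon)$, and
\[
\mu_1=\frac{\varepsilon\Gamma_2}{2\pi}-c_0-\frac{\varpi d}2,\qquad
\mu_2=-\frac{\varepsilon\Gamma_1}{2\pi}-c_0+\frac{\varpi d}2 .
\]
We use $(\mu_1,\mu_2)$ as unknowns in place of $(c_0,\varpi)$, so that
\[
\varpi=\frac{\varepsilon^2(\Gamma_1+\Gamma_2)}{2\pi}-\varepsilon(\mu_1-\mu_2).
\]
Then \eqref{ift} is smooth up to $\varepsilon=0$, and its residual at $(\Psi_j,\mu_j,\nu_j)=(\Psi_j^0,0,0)$ is $O(\varepsilon^2)$.

At $\varepsilon=0$ the linearization decouples into the two Fredholm maps
\[
(\phi,\mu_j,\nu_j)\longmapsto\phi-\cN(W_j\phi)-\mu_jy_1-\nu_j,\qquad \mathcal H\times\R^2\to\mathcal H .
\]
We claim that they are onto. Let $g$ be a distribution, even in $y_2$ and supported in $\overline{B_2}$, that annihilates the range. Then $g=W_j\cN g$ and $\langle g,1\rangle=\langle g,y_1\rangle=0$. So $\psi=\cN g$ is a smooth solution of $\Delta\psi=W_j\psi$.

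By Lemma \ref{lem:ray}, the non-radial part of $\psi$ is a multiple of $\pa_1\Psi_j^0$. It vanishes because $\langle g,y_1\rangle=0$ and $\langle\pa_1\om_j^0,y_1\rangle\ne0$. The radial part vanishes for $r\ge1$ because $\langle g,1\rangle=0$. It therefore vanishes everywhere, by uniqueness for ordinary differential equations. Thus $g=0$, and the claim is proved.

The implicit function theorem, applied on a complement of the kernel, now solves \eqref{ift} with
\[
\|\Psi_j-\Psi_j^0\|_{H^8}+|\mu_j|+|\nu_j|\le C\varepsilon^2 .
\]
Hence $|\varpi|+\|\tilde\om_j-\om_j^0\|_{C^6}\le C\varepsilon^2$. The solution is smooth by elliptic regularity.

For a Crow pair, impose $\Psi_2(y)=-\Psi_1(Ry)$, $\tilde\om_2(y)=-\tilde\om_1(Ry)$ and $\varpi=0$. Solve the equation for $j=1$ in the same way, with $\mu_1$ in place of $c_0$. The equation for $j=2$ follows by symmetry.
\end{proof}

\end{document}
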